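# Sharpness of the phase transition for Ising, Potts and random-cluster models with quenched disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the random-cluster model on $\mathbb Z^d$, $d\ge2$, with cluster weight $q\ge1$ and i.i.d. ferromagnetic couplings of arbitrary law. We prove that disorder-averaged connection probabilities decay exponentially throughout the subcritical phase. In particular, random-bond and bond-diluted Ising and Potts models have exponentially decaying correlations at every temperature above the critical one, including the whole Griffiths phase. In two dimensions we deduce that the self-dual point of a self-dual disorder law is the critical point. The starting point is the idea of Hirsch, Jahnel and Muirhead of converting the influences of a random environment into those that appear in Russo's formula.

## 1. Introduction

### 1.1 The model

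Fix $d\ge2$ and $q\ge1$. Let $\Lambda_n=[-n,n]^d\cap\mathbb Z^d$, $\Lambda_n(x)=x+\Lambda_n$ and $\partial\Lambda_n=\Lambda_n\setminus\Lambda_{n-1}$. Let $E_n$ be the set of nearest-neighbour edges with both ends in $\Lambda_n$.

A boundary condition is a partition $\pi$ of $\partial\Lambda_n$. We write $\pi=0$ (free) for the partition into singletons and $\pi=1$ (wired) for the partition with one block. For $\omega\in\{0,1\}^{E_n}$, let $\omega^\pi$ be the graph of open edges with each block of $\pi$ identified to a point, and let $\mathrm{cl}(\omega^\pi)$ be its number of components. The random-cluster measure with parameters $p_e\in[0,1]$ is
$$\phi^\pi_n(\omega)\ \propto\ q^{\mathrm{cl}(\omega^\pi)}\prod_{e\in E_n}p_e^{\omega_e}(1-p_e)^{1-\omega_e}.$$
Unless stated otherwise, $\leftrightarrow$ means connection by an open path, without using the identifications. The cluster of the origin is $\mathcal C_0$.

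Let the $p_e$ be i.i.d. with law $\mu$, and write $\mathbb P,\mathbb E$ for this randomness. The *averaged measure* is $\Phi^\pi_{n,\mu}=\mathbb E\,\phi^\pi_n$. The free and wired averaged measures have infinite-volume limits $\Phi^0_\mu$ and $\Phi^1_\mu$. Put
$$\theta(\mu)=\Phi^1_\mu(0\leftrightarrow\infty).$$
Write $\mu<\nu$ if $\nu$ stochastically dominates $\mu$ and $\nu\ne\mu$.

### 1.2 Results

**Theorem 1.** *Let $\mu<\nu$ be probability measures on $[0,1]$ with $\theta(\nu)=0$. There are $c,C>0$ such that for all $n\ge1$,*
$$\Phi^1_{n,\mu}(0\leftrightarrow\partial\Lambda_n)\le Ce^{-cn},\qquad \Phi^1_\mu(|\mathcal C_0|>n)\le Ce^{-cn}.\tag{1}$$

Now let $J_e\in[0,\infty)$ be i.i.d. and not almost surely zero. No moment assumption is made, and an atom at $0$ is allowed. Let $\mu_\beta$ be the law of $1-e^{-\beta J_e}$, and set
$$\beta_c=\sup\{\beta\ge0:\theta(\mu_\beta)=0\}.$$
For integer $q\ge2$, this is the threshold for spontaneous magnetization of the Potts model with Hamiltonian $-\sum_{xy}J_{xy}\mathbf 1\{\sigma_x=\sigma_y\}$. The case $q=2$ is the Ising model.

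**Corollary 2.** *The bounds (1) hold for $\mu_\beta$ whenever $\beta<\beta_c$. For integer $q\ge2$ and $\beta<\beta_c$, the infinite-volume Potts state satisfies*
$$0\le\mathbb E\big[\langle\mathbf 1\{\sigma_0=\sigma_x\}\rangle_{\beta,J}-1/q\big]\le Ce^{-c\|x\|_\infty}.$$
*In particular, the averaged susceptibility is finite, and the correlations decay exponentially for almost every $J$.*

For $d=2$, let $\mu^*$ be the image of $\mu$ under the duality map $p\mapsto q(1-p)/(p+q(1-p))$.

**Theorem 3.** *Let $d=2$.*

*(a) If $\beta>\beta_c$, then (1) holds for the dual law $\mu_\beta^*$.*

*(b) If $\mu_\beta^*=\mu_\beta$, then $\beta=\beta_c$. In particular, if $J_e$ takes values $J_1,J_2>0$ with probability $1/2$ each, then*
$$(e^{\beta_cJ_1}-1)(e^{\beta_cJ_2}-1)=q.$$

*(c) If $\beta>\beta_c$, then $[0,N]\times[0,N^{2/3}]$ is crossed horizontally with probability tending to $1$ under its averaged free measure.*

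### 1.3 Previous results and what is new

Without disorder, sharpness is due to Menshikov [M] and Aizenman–Barsky [AB] for $q=1$, to Aizenman–Barsky–Fernández [ABF] for $q=2$, and to Duminil-Copin–Raoufi–Tassion [DRT] for all $q\ge1$. Hutchcroft [H] treats cluster volumes on transitive graphs. Beffara and Duminil-Copin [BD] identified the planar critical point. Recent extensions concern real-valued spins [PV] and percolation with short-range dependencies [HM].

With disorder and $q=1$, the averaged measure is Bernoulli percolation, so nothing new is needed. For $q>1$ the existing proofs do not apply. The quenched measure is not translation invariant and may contain arbitrarily large supercritical regions. The averaged measure does not satisfy the DLR equations [W]. The best results I know of are the following.

* The comparison inequalities of Aizenman, Chayes, Chayes and Newman [ACCN] give exponential decay when $\mathbb E\,p_e$ is below the Bernoulli threshold. Alexander, Cesi, Chayes, Maes and Martinelli [ACCMM] prove exponential decay of Ising correlations in a portion of the Griffiths phase.
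* The formula in Theorem 3(b) was predicted by Fisch [F] and Kinzel–Domany [KD], assuming a unique transition. Chayes and Shtengel [CS] proved vanishing magnetization and infinite susceptibility at the self-dual point. They note that their methods do not exclude that it lies inside a critical phase.
* Wouts [W] built a supercritical coarse graining under a hypothesis (SP), which he conjectured to hold throughout the supercritical phase. Theorem 3(c) is this hypothesis for $d=2$.
* For the planar Ising model with sufficiently weak disorder, the recent preprint [O] obtains scaling limits of interfaces at $\beta_c$.

Theorem 1 reaches the critical point for every $d$, every $q\ge1$ and every disorder law. To my knowledge it is new even for the bond-diluted Ising model. We do not address behaviour at $\beta_c$, site dilution, or (SP) for $d\ge3$.

### 1.4 Method

Hirsch, Jahnel and Muirhead [HJM] prove sharpness for Cox percolation by applying the OSSS inequality to the environment and the particles together. They then bound the influences of the environment by those of the particles, which are the only ones in Russo's formula. Their exploration uses finite-range dependence on the environment, which fails here.

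We instead carry out their conversion of influences inside two inequalities that need no exploration: an entropy inequality and a sharp-threshold inequality (Section 3). The proof then has three steps.

1. Absence of percolation implies that, at a slightly smaller parameter, the averaged one-arm probability is at most $r^{-a}$ for some $a>0$ and infinitely many $r$ (Proposition 10).
2. After another small decrease, the *quenched* one-arm probability is polynomially small outside an event of probability $r^{-L}$, where $L$ is arbitrarily large (Proposition 11).
3. A union bound now controls all revealments in a box simultaneously. The OSSS inequality can therefore be applied with the disorder frozen (Proposition 12).

## 2. Known facts

We use the following standard properties of $\phi^\pi_n$; see [G1, Chapters 2–4].

* It satisfies the FKG inequality and is stochastically increasing in $\pi$ and in each $p_e$. The same holds after conditioning on the states of some edges.
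* It is *monotonic*: such a conditional law is stochastically increasing in the prescribed states.
* It has the *domain Markov property*. Given the edges outside a sub-box, the law inside is the random-cluster measure with the induced boundary condition. This lies between the free and wired measures of the sub-box.

By Harris' inequality for the $p_e$, the averaged measures also satisfy the FKG inequality. The measures $\Phi^0_\mu,\Phi^1_\mu$ are invariant under lattice symmetries and ergodic; see [CS].

Write $|\omega|$ for the number of open edges. If $\phi'$ stochastically dominates $\phi$ on a finite edge set, a monotone coupling gives
$$\|\phi'-\phi\|_{\rm TV}\le\phi'(|\omega|)-\phi(|\omega|).\tag{2}$$

We also use three inequalities.

**OSSS for monotonic measures** [DRT, Theorem 1.1]. Let $\phi$ be a monotonic measure on a finite edge set and $A$ an increasing event. If a decision tree determining $A$ queries $e$ with probability $\delta_e$, then
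$$\phi(A)(1-\phi(A))\le\sum_e\delta_e\,\mathrm{Cov}_\phi(\mathbf 1_A,\omega_e).\tag{3}$$

**Influence inequality** ([BKKKL], [FK]; see [G2, §4.5]). Let $B\subset[0,1]^N$ be an increasing Borel set of Lebesgue measure $P\in(0,1)$. Let $\mathrm{Inf}_i$ be the probability that setting coordinate $i$ to $0$ or to $1$ gives different values of $\mathbf 1_B$. For an absolute constant $c>0$,
$$\sum_i\mathrm{Inf}_i\ge cP(1-P)\log\frac1{2\max_i\mathrm{Inf}_i}.\tag{4}$$

**Subadditivity of entropy** [BLM, Chapter 4]. Let $\mathrm{Ent}(f)=\mathbb E[f\log f]-\mathbb Ef\log\mathbb Ef$. For a positive function of independent variables, $\mathrm{Ent}(f)\le\sum_i\mathbb E\,\mathrm{Ent}_i(f)$, where $\mathrm{Ent}_i$ is taken in the $i$-th variable alone.

## 3. Converting the influence of the disorder

Let $A$ be an increasing event in a box, with any boundary condition. Let $F_e^0$ and $F_e^1$ be the values of $\phi(A)$ when $p_e$ is replaced by $0$ and by $1$. Put $I_e=F_e^1-F_e^0\ge0$. Splitting the partition function according to $\omega_e$ gives
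$$\phi(A)=F_e^0+a_eI_e,\qquad a_e=\phi(\omega_e=1)=\frac{p_e}{p_e+\kappa_e(1-p_e)}.\tag{5}$$
Here $\kappa_e\in[1,q]$ is the ratio of the partition functions with $p_e=0$ and $p_e=1$. None of $F_e^0,F_e^1,I_e,\kappa_e$ depends on $p_e$.

### 3.1 Reduction to bounded disorder

**Lemma 4.** *Let $\mu<\nu$. There are $T>0$ and bounded i.i.d. variables $\xi_e$ with the following property. For $t\in[0,T]$, the averaged measure $\Phi^\pi_{n,t}$ defined by $p_e/(1-p_e)=e^{t+\xi_e}$ lies stochastically between $\Phi^\pi_{n,\mu}$ and $\Phi^\pi_{n,\nu}$, for all $n$ and $\pi$.*

*Proof.* For a law $\lambda$ on $[0,1]$, put
$$m_\kappa(\lambda)=\int\frac{p}{p+\kappa(1-p)}\,d\lambda(p).$$
Suppose $m_\kappa(\lambda)\le m_\kappa(\lambda')$ for all $\kappa\in[1,q]$. By (5), changing the law of one $p_e$ from $\lambda$ to $\lambda'$ cannot decrease $\mathbb E\phi(A)$. Changing the edges one at a time shows that the averaged measures are ordered. This is the comparison method of [ACCN].

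The integrand is strictly increasing in $p$, so $m_\kappa(\nu)-m_\kappa(\mu)>0$. By continuity this difference is at least some $2\eta>0$ on $[1,q]$. Sample $p$ from $(\mu+\nu)/2$, and let $\xi$ be $\log(p/(1-p))$ truncated to $[-K,K]$. For $K$ large and $T$ small, the law with log-odds $t+\xi$ has $m_\kappa$ within $\eta$ of $(m_\kappa(\mu)+m_\kappa(\nu))/2$, uniformly in $\kappa\in[1,q]$ and $t\in[0,T]$. ∎

**Conventions until the end of Section 6.** We work with such a family. Write $\phi^\pi_{n,t}$ for the quenched measures and $\Phi_t$ for the infinite-volume wired averaged measure. All parameters lie in $[0,T]$. Constants $c,C>0$ may depend on $d,q,T$, the law of $\xi_e$, and parameters fixed in the statement being proved. They do not depend on scales, events or boundary conditions.

All conditional probabilities that an edge is open now lie in $[c,1-c]$. Moreover,
$$\partial_{\xi_e}\phi_t(A)=\mathrm{Cov}_{\phi_t}(\mathbf 1_A,\omega_e)=a_e(1-a_e)I_e,\qquad\partial_t\phi_t(A)=\sum_e\mathrm{Cov}_{\phi_t}(\mathbf 1_A,\omega_e).\tag{6}$$
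In the rest of this section the box and the boundary condition are arbitrary and omitted from the notation.

### 3.2 Sprinkling

For a nonempty increasing event $A$, let $H_A(\omega)$ be the least number of edges that must be opened in $\omega$ for $A$ to occur. The next lemma is a version of inequalities of Grimmett and Piza [GP].

**Lemma 5.** *For $\varepsilon>0$ there is $\rho\in(0,1)$ such that the following hold for every $\xi$. Here $\zeta$ is a Bernoulli$(\rho)$ configuration independent of $\omega$.*

*(i) If $\omega\sim\phi_t$, then $\omega\vee\zeta$ is dominated by $\phi_{t+\varepsilon}$. Hence $\phi_{t+\varepsilon}(A)\ge\phi_t(\rho^{H_A})$.*

*(ii) If $\omega\sim\phi_{t+\varepsilon}$, then $\omega\wedge(1-\zeta)$ dominates $\phi_t$.*

*(iii) $\phi_t(A)\le\exp(-\varepsilon\,\phi_{t+\varepsilon}(H_A))$.*

*Proof.* Condition on the states of any set of edges not containing $e$. Raising the log-odds parameter of $e$ by $\varepsilon$ multiplies the conditional odds that $e$ is open by $e^\varepsilon$. Raising the other parameters does not decrease these odds. So the conditional probability increases by at least a constant $\rho>0$ from $t$ to $t+\varepsilon$. Sampling edges one at a time and using monotonicity gives (i) and (ii).

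The function $|\omega|+H_A(\omega)$ is increasing, and $H_A=0$ on $A$. By FKG,
$$\partial_t\phi_t(A)=\mathrm{Cov}(\mathbf 1_A,|\omega|)\ge-\mathrm{Cov}(\mathbf 1_A,H_A)=\phi_t(A)\phi_t(H_A).$$
Since $\phi_t(H_A)$ decreases in $t$, integration gives (iii). ∎

### 3.3 Averaged and typical probabilities

**Lemma 6.** *For $\varepsilon>0$ there is $\gamma\in(0,1]$ such that every nonempty increasing event $A$ satisfies*
$$\Phi_t(A)\le\frac1{\mathbb E[\phi_{t+\varepsilon}(A)^{-\gamma}]}\le\exp\big(\gamma\,\mathbb E\log\phi_{t+\varepsilon}(A)\big).$$

*Proof.* Let $g=\log\phi_t(A)$. We have $cF_e^1\le\phi_t(A)\le F_e^1$. By (6), $\partial_{\xi_e}g$ is therefore comparable to $I_e/F_e^1$, which lies in $[0,1]$ and does not depend on $\xi_e$. As $\xi_e$ is bounded, the oscillation of $g$ in this variable satisfies
$$(\mathrm{osc}_e\,g)^2\le C\,I_e/F_e^1\le C'\,\partial_{\xi_e}g.\tag{7}$$

Let $\psi(\lambda)=\log\mathbb E_e\,e^{\lambda g}$, where only $\xi_e$ is integrated. Then $\psi''\le(\mathrm{osc}_e\,g)^2/4$, since $\psi''$ is a variance. For all real $\lambda$,
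$$\frac{\mathrm{Ent}_e(e^{\lambda g})}{\mathbb E_e\,e^{\lambda g}}=\int_0^\lambda u\psi''(u)\,du\le\frac{\lambda^2}8(\mathrm{osc}_e\,g)^2.$$
Subadditivity of entropy, (7) and (6) give a constant $K$ such that
$$\mathrm{Ent}(e^{\lambda g})\le K\lambda^2\,\mathbb E[e^{\lambda g}\partial_tg].$$

Consider the smooth function $\Psi(\lambda,t)=\lambda^{-1}\log\mathbb E\,e^{\lambda g}$, with $\Psi(0,t)=\mathbb Eg$. The last inequality says that $\partial_\lambda\Psi\le K\partial_t\Psi$. Also $\partial_t\Psi\ge0$. Take $\gamma=\min\{1,\varepsilon/(2K)\}$. Then $\Psi$ is nondecreasing along the segment from $(\gamma,t)$ to $(-\gamma,t+\varepsilon)$, so
$$\mathbb E[\phi_t(A)^\gamma]\;\mathbb E[\phi_{t+\varepsilon}(A)^{-\gamma}]\le1.$$
Conclude using $\phi_t(A)\le\phi_t(A)^\gamma$ and Jensen's inequality. ∎

The interpolation in $(\lambda,t)$ is modelled on the hypercontractivity argument of Bobkov, Gentil and Ledoux [BGL].

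### 3.4 A sharp-threshold inequality

**Lemma 7.** *Every nontrivial increasing event $A$ satisfies*
$$\frac d{dt}\log\frac{\Phi_t(A)}{1-\Phi_t(A)}\ge c\log\frac{c}{\max_e\mathbb E\,\mathrm{Cov}_{\phi_t}(\mathbf 1_A,\omega_e)}.$$

*Proof.* We add the disorder to the encoding used by Graham and Grimmett [GG]. Order the edges and take independent uniform variables $U_e,V_e$. Realize $\xi_e$ as a bounded nondecreasing function of $V_e$. Successively declare $e$ open if $U_e$ exceeds the $\phi_t$-probability that $e$ is closed given the earlier edges $\omega_{<e}$. The resulting configuration has law $\Phi_t$ and is increasing in $(U,V)$.

By (5), the influence of $V_e$ on $A$ is at most $\mathbb EI_e$.

If $U_e$ is set to $1$, the probability of $A$ given $\xi$ is the $\phi_t$-mean of $\phi_t(A\mid\omega_{<e},\omega_e=1)$. This is an increasing function of $\omega_{<e}$. Its mean is therefore at most its mean under $\phi_t(\cdot\mid\omega_e=1)$, which is $F_e^1$. Similarly, setting $U_e=0$ gives probability at least $F_e^0$. So the influence of $U_e$ is also at most $\mathbb EI_e$.

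By (6), $I_e\le C\,\mathrm{Cov}_{\phi_t}(\mathbf 1_A,\omega_e)$. The claim follows from (4) and (6). ∎

## 4. Boundary conditions and two-arm events

For an edge $e$ at the origin, and for $m<n$, define
$$\Delta_n(t)=\Phi^1_{n,t}(\omega_e)-\Phi^0_{n,t}(\omega_e),\qquad W_{m,n}(t)=\sum_{f\in E_m}\big(\phi^1_{n,t}(\omega_f)-\phi^0_{n,t}(\omega_f)\big).$$
The second quantity is random. The next lemma is a quantitative form of the classical free-energy argument for uniqueness at almost every parameter.

**Lemma 8.** *For $m\ge1$ and $n\ge2m$,*
$$\int_0^T\Delta_n\,dt\le\frac Cn,\qquad\int_0^T\mathbb EW_{m,n}\,dt\le\frac{Cm^d}n.\tag{8}$$
*For every increasing event $A$ depending only on $E_m$,*
$$\Phi^1_{n,t}(A)\le\Phi^0_{n,t+\varepsilon}(A)+\frac{Cm^d}{\varepsilon n}.\tag{9}$$

*Proof.* Let $Z^\pi=\sum_\omega q^{\mathrm{cl}(\omega^\pi)}\exp\big(\sum_{f\in E_n}(t+\xi_f)\omega_f\big)$. Then $|\log(Z^1/Z^0)|\le|\partial\Lambda_n|\log q$, and
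$$\partial_t\log(Z^1/Z^0)=\phi^1_{n,t}(|\omega|)-\phi^0_{n,t}(|\omega|).$$
For $x\in\Lambda_n$ we have $\Lambda_n\subset\Lambda_{2n}(x)$. By comparison of boundary conditions, the expectation of the right side is at least $|E_n|\Delta_{2n}(t)$. Integrating gives the first bound, because $\Delta_n$ is nonincreasing in $n$.

For $x\in\Lambda_m$ we have $\Lambda_{n-m}(x)\subset\Lambda_n$. Hence $\mathbb EW_{m,n}\le|E_m|\Delta_{n-m}$, which gives the second bound.

Finally, for $u\in[t,t+\varepsilon]$, (2) gives
$$\Phi^1_{n,t}(A)-\Phi^0_{n,t+\varepsilon}(A)\le\Phi^1_{n,u}(A)-\Phi^0_{n,u}(A)\le\mathbb EW_{m,n}(u).$$
Average over $u$ to obtain (9). ∎

**Lemma 9.** *Let $q>1$, $1\le m<n$ and $x,y\in\Lambda_m$. For every $\xi$, $t$ and $\pi$,*
$$\phi^\pi_{n,t}(x\leftrightarrow\partial\Lambda_n,\ y\leftrightarrow\partial\Lambda_n,\ x\not\leftrightarrow y)\le C\left(\frac{m^d\,W_{m,n}(t)}{\phi^0_{m,t}(x\leftrightarrow y)}\right)^{1/2}.$$

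*Proof.* Omit $t$ and put $\tau=\phi^0_m(x\leftrightarrow y)$. For a partition $\alpha$ of $\partial\Lambda_m$, let $G_\alpha$ be the event that $x$ and $y$ are connected in $\omega^\alpha$. Set
$$g(\alpha)=\phi^\alpha_m(G_\alpha)\ge\tau,\qquad w(\alpha)=\phi^\alpha_m(|\omega|).$$

*Merging two blocks.* Let $\alpha'$ be obtained from $\alpha$ by merging blocks $B_1,B_2$. Let $K$ be the event that $B_1$ and $B_2$ are connected in $\omega^\alpha$, and put $z=\phi^\alpha_m(K)$. The density of $\phi^{\alpha'}_m$ with respect to $\phi^\alpha_m$ is proportional to $q^{\mathbf 1_K}$. By (2),
$$\delta:=w(\alpha')-w(\alpha)\ge\phi^{\alpha'}_m(K)-z=\frac{(q-1)z(1-z)}{1+(q-1)z}\ge\frac{q-1}q\,z(1-z).$$

Let $L$ be the increasing event that, in $\omega^\alpha$, one of $x,y$ is connected to $B_1$ and the other to $B_2$. Then $G_{\alpha'}=G_\alpha\cup L$ and $L\cap G_\alpha=L\cap K$. Put $v=\phi^\alpha_m(L\setminus G_\alpha)$. We have $1-z\ge v$. By FKG, also $z\ge\phi^\alpha_m(L\cap G_\alpha)\ge v\tau$. Thus $v^2\le C\delta/\tau$. Using (2) again,
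$$g(\alpha')-g(\alpha)\le\min\{\delta,1\}+v\le C(\delta/\tau)^{1/2}.$$

*General partitions.* If $\alpha^1$ is coarser than $\alpha^0$, it is reached by at most $|\partial\Lambda_m|$ merges. Cauchy–Schwarz gives
$$g(\alpha^1)-g(\alpha^0)\le C\big(m^d(w(\alpha^1)-w(\alpha^0))/\tau\big)^{1/2}.\tag{10}$$

Couple $\phi^0_n$ and $\phi^1_n$ monotonically. Let $\alpha^0,\alpha^1$ be the partitions of $\partial\Lambda_m$ induced by the edges outside $E_m$, together with the respective boundary conditions. By the domain Markov property, $w(\alpha^1)-w(\alpha^0)$ has mean $W_{m,n}$. Likewise, $g(\alpha^1)-g(\alpha^0)$ has mean $\phi^1_n(G^+)-\phi^0_n(G)$, where
$$G=\{x\leftrightarrow y\},\qquad G^+=G\cup\{x\leftrightarrow\partial\Lambda_n,\ y\leftrightarrow\partial\Lambda_n\}.$$
Both events are increasing, so $\phi^\pi_n(G^+\setminus G)\le\phi^1_n(G^+)-\phi^0_n(G)$. Now apply (10) and Jensen's inequality. ∎

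## 5. From no percolation to a power bound

**Proposition 10.** *Let $q>1$ and $t<t'$, and suppose $\Phi_{t'}(0\leftrightarrow\infty)=0$. There is $a>0$ such that $\Phi^1_{r,t}(0\leftrightarrow\partial\Lambda_r)\le r^{-a}$ for infinitely many $r$.*

Steps 1 and 2 below follow the pattern of Cerf's two-arm estimate for Bernoulli percolation [C], with Lemma 9 replacing the use of independence. Averaging over radii to control influences, as in Step 4, is used in [DKT].

*Proof.* Put $\varepsilon=(t'-t)/5$ and $t_i=t+i\varepsilon$. It suffices to prove that
$$\text{for some }b>0,\quad\Phi_{t_1}(0\leftrightarrow\partial\Lambda_r)\le r^{-b}\text{ for infinitely many }r.\tag{11}$$
Indeed, for such $r$ and $R=r^{d+1}$, (9) gives
$$\Phi^1_{R,t}(0\leftrightarrow\partial\Lambda_R)\le\Phi^1_{R,t}(0\leftrightarrow\partial\Lambda_r)\le r^{-b}+C/r.$$
Suppose that (11) fails. In particular, $\Phi_{t_1}(0\leftrightarrow\partial\Lambda_r)\ge c/r$ for all $r\ge1$.

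**Step 1: two-point lower bounds.** By a union bound and symmetry, some $z\in\partial\Lambda_r$ with $z_1=r$ is connected to $0$ inside $\Lambda_r$ with $\Phi_{t_1}$-probability at least $cr^{-d}$. Reflect in the hyperplane $\{x_1=r\}$ and use FKG. It follows that $0$ and $2r\mathbf e_1$ are connected inside $\Lambda_r\cup\Lambda_r(2r\mathbf e_1)$ with probability at least $cr^{-2d}$.

Changing one coordinate at a time, with single open edges to correct parity, we get
$$\Phi_{t_1}(x\leftrightarrow y\text{ inside }\Lambda_{2s})\ge cs^{-2d^2}\qquad(x,y\in\Lambda_s).$$
Let $m=s^{2d^2+d+1}$. For large $s$, (9) gives $\Phi^0_{m,t_2}(x\leftrightarrow y)\ge cs^{-2d^2}$. By Lemma 6,
$$\mathbb E\big[\phi^0_{m,u}(x\leftrightarrow y)^{-\gamma}\big]\le Cs^{2d^2}\qquad(x,y\in\Lambda_s,\ u\ge t_3).\tag{12}$$

**Step 2: uniqueness of crossing clusters.** Let $\mathcal U(s,n)$ be the event that two distinct clusters of $\omega|_{E_n}$ each meet both $\Lambda_s$ and $\partial\Lambda_n$. Sum Lemma 9 over $x,y\in\Lambda_s$, using $\min\{1,X^{1/2}\}\le X^{\gamma/2}$ in each term. By Cauchy–Schwarz, Jensen and (12), for $n\ge2m$ and $u\ge t_3$,
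$$\mathbb E\max_\pi\phi^\pi_{n,u}(\mathcal U(s,n))\le Cs^{2d+d^2}\big(m^d\,\mathbb EW_{m,n}(u)\big)^{\gamma/2}.$$
By (8) and Jensen, the integral of the right side is at most $Cs^{2d+d^2}(m^{2d}/n)^{\gamma/2}$. We can therefore fix an integer $M\ge2$ such that, for all large $s$,
$$\int_{t_3}^{t_5}\Upsilon_s(u)\,du\le\frac1s,\qquad\text{where }\ \Upsilon_s(u)=\mathbb E\max_\pi\phi^\pi_{s^M,u}(\mathcal U(s,s^M)).\tag{13}$$

**Step 3: some annuli are not too likely to be crossed.** Let $s_j=2^{M^j}$. By (13) and the domain Markov property, there is $u\in[t_4,t_5]$ with
$$\sum_j\Phi_u(\mathcal U(s_j,s_{j+1}))<\infty.$$

Suppose also that $\sum_j\Phi_u(\Lambda_{s_j}\not\leftrightarrow\partial\Lambda_{s_{j+2}})<\infty$. Then almost surely, for all large $j$, there is an open path from $\Lambda_{s_j}$ to $\partial\Lambda_{s_{j+2}}$, and $\mathcal U(s_{j+1},s_{j+2})$ fails. Consecutive paths then belong to the same cluster, which must be infinite. This is impossible because $u\le t'$.

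So the second series diverges, and its $j$-th term exceeds $j^{-2}$ infinitely often. Hence there are arbitrarily large $s$ such that
$$\Phi_{t_4}(\Lambda_s\not\leftrightarrow\partial\Lambda_n)>\frac1{\log s},\qquad n=s^{M^2}.\tag{14}$$

**Step 4: a sharp threshold.** Fix a large such $s$. Choose $N\ge n^{d+1}$ so large that (14) also holds for $\Phi^1_{2N,t_4}$. In this step write $\phi_u=\phi^1_{2N,u}$ and $P_u=\mathbb E\phi_u$. Put
$$h=\lfloor s^{1/(2M)}\rfloor,\qquad\ell=h^M\le\sqrt s,\qquad A_k=\{\Lambda_k\leftrightarrow\partial\Lambda_{2n-k}\}\quad(0\le k\le s).$$
The events $A_k$ increase with $k$, and all are contained in $\{\Lambda_s\leftrightarrow\partial\Lambda_n\}$. The differences $A_{k+2\ell}\setminus A_k$ are disjoint as $k$ ranges over multiples of $2\ell$. So there is $k\le s-2\ell$ with
$$\int_{t_3}^{t_4}P_u(A_{k+2\ell}\setminus A_k)\,du\le\frac C{\sqrt s}.\tag{15}$$
We claim that for every $e\in E_{2N}$,
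$$\mathbb E\,\mathrm{Cov}_{\phi_u}(\mathbf 1_{A_k},\omega_e)\le\mathbb EW_{2n,N}(u)+\Delta_h(u)+\Upsilon_h(u)+P_u(A_{k+2\ell}\setminus A_k).\tag{16}$$

If $e\notin E_N$, condition on the edges outside $E_N$. The covariance is at most $\phi^1_{N,u}(A_k)-\phi^0_{N,u}(A_k)\le W_{2n,N}(u)$.

If $e\in E_N$, let $x$ be an endpoint of $e$. Let $A^+\supset A_k$ be the event that $A_k$ occurs after all edges of $\Lambda_h(x)$ are opened. Then
$$\mathrm{Cov}_{\phi_u}(\mathbf 1_{A_k},\omega_e)\le\mathrm{Cov}_{\phi_u}(\mathbf 1_{A^+},\omega_e)+\phi_u(A^+\setminus A_k).$$
The event $A^+$ does not depend on the edges of $\Lambda_h(x)$. By the domain Markov property, the first term has expectation at most $\Delta_h(u)$.

On $A^+\setminus A_k$, one cluster joins $\Lambda_h(x)$ to $\Lambda_k$, and a different cluster joins $\Lambda_h(x)$ to $\partial\Lambda_{2n-k}$. There are three cases.

* If $\Lambda_\ell(x)$ meets $\Lambda_k$, the second cluster realizes $A_{k+2\ell}$.
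* If $\Lambda_\ell(x)$ meets $\partial\Lambda_{2n-k}$, the first cluster realizes $A_{k+2\ell}$.
* Otherwise both clusters leave $\Lambda_\ell(x)$, so the translate of $\mathcal U(h,\ell)$ by $x$ occurs.

This proves (16).

By (8), (13) and (15), the right side of (16) has integral at most $C/h$ over $[t_3,t_4]$. It is thus at most $C'/h$ on a subset of measure at least $\varepsilon/2$. By Lemma 7 and monotonicity, the log-odds of $P_u(A_k)$ increase by at least $c\log s$ between $t_3$ and $t_4$. By (14), the odds at $t_4$ are at most $\log s$. Therefore
$$\Phi_{t_1}(0\leftrightarrow\partial\Lambda_{2n})\le P_{t_3}(A_k)\le s^{-c}\log s.$$
Since $n=s^{M^2}$ and $s$ is arbitrarily large, (11) holds after all. This contradiction completes the proof. ∎

## 6. From a power bound to exponential decay

The exponent $a$ in Proposition 10 may be tiny, so Markov's inequality alone does not allow a union bound over a box. The next proposition removes this obstacle. An open connection either has many disjoint small cuts, which thinning destroys, or contains many almost disjoint paths, which is very unlikely.

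**Proposition 11.** *Let $t<t'$ and $a,L>0$. There is $b\in(0,1]$ such that, for every $r\ge2$ with $\Phi^1_{r,t'}(0\leftrightarrow\partial\Lambda_r)\le r^{-a}$,*
$$\mathbb P\big(\phi^1_{r,t}(0\leftrightarrow\partial\Lambda_r)>2r^{-b}\big)\le r^{-L}.$$

*Proof.* Put $\varepsilon=(t'-t)/4$ and $t_i=t+i\varepsilon$. Take $\rho$ and $\gamma$ from Lemmas 5 and 6. Write $\phi_u=\phi^1_{r,u}$ and
$$A=\{0\leftrightarrow\partial\Lambda_r\},\qquad D=\mathbb E\,\phi_{t_3}(H_A).$$
Lemma 5(i) and Jensen's inequality give $r^{-a}\ge\mathbb E\phi_{t_4}(A)\ge\rho^D$. Hence
$$D\ge\frac{a\log r}{\log(1/\rho)}.\tag{17}$$
Fix an integer $k\ge2$ such that $\gamma\varepsilon ka\ge2(L+1)\log(1/\rho)$. It does not depend on $r$.

Let $B$ be the increasing event that there are $k$ open paths from $0$ to $\partial\Lambda_r$ such that at most $D/2$ edges belong to more than one of them.

*The event $B$ is unlikely.* We may assume that $B$ is nonempty. Consider any configuration $\omega$ and any $k$ paths from $0$ to $\partial\Lambda_r$ with at most $D/2$ shared edges. Each path contains at least $H_A(\omega)$ edges that are closed in $\omega$. At least $H_A(\omega)-D/2$ of these belong to no other path. Thus
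$$H_B\ge k(H_A-D/2),\qquad\text{and so}\qquad\mathbb E\,\phi_{t_3}(H_B)\ge kD/2.$$
By Lemma 6, Lemma 5(iii) and (17),
$$\mathbb E\,\phi_{t_1}(B)\le\exp\big(\gamma\,\mathbb E\log\phi_{t_2}(B)\big)\le e^{-\gamma\varepsilon kD/2}\le r^{-L-1}.\tag{18}$$

*Outside $B$ there are many small cuts.* Let $\omega\in A\setminus B$. A *small cut* is a set of fewer than $k$ open edges whose closure destroys $A$. Take a maximal family of pairwise disjoint small cuts. We claim that it has more than $D/(2k)$ members.

Otherwise its union $S$ has at most $D/2$ edges. Give capacity $k$ to the edges of $S$ and capacity $1$ to all other open edges. A set of capacity less than $k$ separating $0$ from $\partial\Lambda_r$ would be a small cut disjoint from $S$, contradicting maximality. By the integer max-flow min-cut theorem, there are $k$ open paths from $0$ to $\partial\Lambda_r$ that share only edges of $S$. Then $\omega\in B$, a contradiction.

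*Thinning.* Close each edge independently with probability $\rho$. The cuts of the family are closed independently, each with probability at least $\rho^k$. By Lemma 5(ii) and (17), for every $\xi$,
$$\phi_t(A)\le\phi_{t_1}(B)+(1-\rho^k)^{D/(2k)}\le\phi_{t_1}(B)+r^{-b},$$
with $b\in(0,1]$ independent of $r$. Finally, (18) and Markov's inequality give $\mathbb P(\phi_{t_1}(B)>r^{-b})\le r^{-L}$. ∎

**Proposition 12.** *Let $t<t'$ and $a>0$. Suppose that $\Phi^1_{r,t'}(0\leftrightarrow\partial\Lambda_r)\le r^{-a}$ for infinitely many $r$. Then $\Phi^1_{N,t}(0\leftrightarrow\partial\Lambda_N)$ and $\Phi_t(|\mathcal C_0|>N)$ decay exponentially in $N$.*

*Proof.* **Step 1: OSSS with frozen disorder.** Put $t''=(t+t')/2$. Take a large $r$ as in the hypothesis and let $n=r^2$. Apply Proposition 11 at $t''$ with $L=4d+2$, and take a union bound over $y\in\Lambda_n$. By comparison of boundary conditions, outside an event of $\mathbb P$-probability at most $Cn^{-d-1}$,
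$$\phi^1_{2n,u}(y\leftrightarrow\partial\Lambda_r(y))\le2r^{-b}\qquad\text{for all }y\in\Lambda_n,\ u\le t''.\tag{19}$$

Fix $\xi$ satisfying (19), and let $F(u)=\phi^1_{2n,u}(0\leftrightarrow\partial\Lambda_n)$. For $1\le j\le n$, consider the decision tree that explores, inside $\Lambda_n$, the clusters meeting $\partial\Lambda_j$. It determines $\{0\leftrightarrow\partial\Lambda_n\}$. It queries an edge only if one of its endpoints is connected to $\partial\Lambda_j$.

For each $y$, at most $2r$ values of $j$ satisfy $|j-\|y\|_\infty|<r$. Averaged over $j$, the probability of querying a given edge is therefore at most
$$2(2r/n+2r^{-b})\le8r^{-b}.$$
By (3) and (6), $F'\ge r^bF(1-F)/8$ on $[t,t'']$. Closing the edges at the origin shows that $1-F\ge c$. Hence $F(t)\le e^{-cr^b}$.

Averaging over $\xi$ gives $\Phi^1_{2n,t}(0\leftrightarrow\partial\Lambda_n)\le Cn^{-d-1}$. A union bound over starting points in $\Lambda_n$ then shows that, for arbitrarily large $n$,
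$$\sigma_n:=\Phi^1_{3n,t}(\Lambda_n\leftrightarrow\partial\Lambda_{2n})\le C/n.\tag{20}$$

**Step 2: coarse graining.** Call $z\in\mathbb Z^d$ *active* if $\Lambda_n(nz)\leftrightarrow\partial\Lambda_{2n}(nz)$. Let $\Gamma_j$ be the event that some connected set of $j$ active sites contains $0$.

There are at most $K^j$ connected sets of size $j$ containing $0$, with $K=K(d)$. Each has at least $7^{-d}j$ sites in one class modulo $7\mathbb Z^d$, and the boxes $\Lambda_{3n}(nz)$ of these sites are disjoint. By the domain Markov property, the quenched probability that they are all active is at most the product of the corresponding wired probabilities. These factors are independent under $\mathbb P$. Thus, for $N\ge n(j+2)$,
$$\Phi^1_{N,t}(\Gamma_j)\le\big(K\sigma_n^{7^{-d}}\big)^j\le e^{-j},$$
where we use (20) to fix $n$ so that the last inequality holds. The same bound holds for $\Phi_t$.

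If $\mathcal C_0\not\subset\Lambda_{4n}$, the sites $\lfloor x/n\rfloor$ with $x\in\mathcal C_0$ form a connected set of active sites containing $0$. So for large $N$, the event $\{0\leftrightarrow\partial\Lambda_N\}$ implies $\Gamma_{\lfloor N/n\rfloor-2}$, and $\{|\mathcal C_0|>N\}$ implies $\Gamma_{\lfloor N/n^d\rfloor}$. Both claims follow. ∎

## 7. Proofs of the main results

**Proof of Theorem 1.** If $q=1$, the averaged measures are Bernoulli percolations with parameters $\int p\,d\mu<\int p\,d\nu\le p_c$. The result is then classical [M, AB, H].

Let $q>1$ and take the family from Lemma 4. Since $\theta(\nu)=0$, we have $\Phi_T(0\leftrightarrow\infty)=0$. Proposition 10 gives a power bound at $T/2$. Proposition 12 gives exponential decay at $t=0$. The measures at $t=0$ dominate those with law $\mu$, which proves (1). ∎

**Proof of Corollary 2.** For $\beta<\beta'<\beta_c$ we have $\mu_\beta<\mu_{\beta'}$ and $\theta(\mu_{\beta'})=0$, so Theorem 1 applies. By the Edwards–Sokal coupling [G1], the truncated Potts correlation equals $1-1/q$ times the quenched probability of $\{0\leftrightarrow x\}$. This gives the averaged bound. Markov's inequality and Borel–Cantelli give the almost sure statement. ∎

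**Proof of Theorem 3.** We first record three facts.

1. If $\omega\sim\Phi^0_\mu$, its dual configuration has law $\Phi^1_{\mu^*}$ on the dual lattice. This is planar duality applied for each realization of the disorder.

2. If $\mu<\nu$, then $\Phi^0_\nu$ dominates $\Phi^1_\mu$. This follows from Lemma 4 by letting $n\to\infty$ in (9).

3. If $\mu\notin\{\delta_0,\delta_1\}$ and $\Phi^0_\mu$ percolates, then $\theta(\mu^*)=0$.

To prove fact 3, note that changing one $p_e$ changes the partition function by at most a factor $q$. Under the averaged measure, the odds that $e$ is open given all other edges are therefore within a factor $q^2$ of $\mathbb Ep_e/(1-\mathbb Ep_e)$. This bound passes to infinite volume. By Burton–Keane [BK], there is at most one infinite primal cluster and at most one infinite dual cluster.

No translation-invariant FKG measure on $\mathbb Z^2$ has almost surely a unique infinite primal cluster and a unique infinite dual cluster. This is Sheffield's theorem; see [DRT, Theorem 1.5]. Together with ergodicity and fact 1, it proves fact 3.

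*(a)* Choose $\beta'\in(\beta_c,\beta)$. By fact 2, $\Phi^0_{\mu_{\beta'}}$ percolates. By fact 3, $\theta(\mu^*_{\beta'})=0$. Since $\mu_\beta^*<\mu_{\beta'}^*$, Theorem 1 applies.

*(b)* Let $\mu_\beta^*=\mu_\beta$. If $\beta>\beta_c$, then (a) gives $\theta(\mu_\beta)=0$, a contradiction.

If $\beta<\beta_c$, Corollary 2 and fact 1 give exponential decay of both primal and dual connections under $\Phi^0_{\mu_\beta}$. This is impossible, because $[0,n+1]\times[0,n]$ always has a horizontal primal crossing or a vertical dual crossing. Hence $\beta=\beta_c$.

The displayed formula follows because duality maps the odds $v=e^{\beta J}-1$ to $q/v$.

*(c)* First consider the averaged free measure on $R=[0,N]\times[-\sqrt N,\sqrt N]$. Let $j_1$ be maximal with $2^{j_1+3}\le\sqrt N$, and let $j_0$ be a large constant. Require the following open crossings:

* for $j_0\le j<j_1$, a horizontal crossing of $[2^j,2^{j+2}]\times[0,2^j]$ and a vertical crossing of $[2^{j+1},2^{j+2}]\times[0,2^{j+1}]$;
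* the mirror images of these at the right end of $R$;
* a horizontal crossing of $[2^{j_1},N-2^{j_1}]\times[0,2^{j_1}]$.

A rectangle with index $j$ is at distance at least $2^j$ from the boundary of $R$. By (a), duality and the domain Markov property, the total failure probability is at most
$$C\sum_{j\ge j_0}2^je^{-c2^j}+CNe^{-c\sqrt N}\le\tfrac12$$
for $j_0$ and $N$ large.

Require also that all edges of $[0,2^{j_0}]^2$ and of its mirror image are open. These events together give a horizontal crossing of $R$. By FKG, its probability is at least some $c'>0$ independent of $N$.

The rectangle $[0,N]\times[0,N^{2/3}]$ contains at least $cN^{1/6}$ disjoint translates of $R$. Its averaged free measure dominates the product of their averaged free measures. It is therefore crossed with probability at least $1-(1-c')^{cN^{1/6}}$, which tends to $1$. ∎
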